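# The minimal volume product of subspaces of $L_p$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that among the $n$-dimensional subspaces of $L_p$, $1<p<\infty$, the space $\ell_p^n$ is the unique minimizer of the volume product. This gives the sharp lower bound for central sections and projections of $\ell_p$-balls of every codimension. The bound exceeds Mahler's bound $4^n/n!$ by a factor exponential in $n$. We also prove a stability estimate. The inequality follows from an exact computation of the Gromov width of $\{\|x\|_K^p+\|y\|_{K^\circ}^q<1\}$.

## 1. Introduction

All normed spaces are real and all convex bodies are origin-symmetric. For a body $K\subset\mathbb R^n$, write $\|\cdot\|_K$ for its norm, $K^\circ$ for its polar, and $P(K)=|K|\,|K^\circ|$ for its volume product. Unless stated otherwise, $1<p<\infty$ and $1/p+1/q=1$. The unit ball $B_p^n$ of $\ell_p^n$ satisfies
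$$
P(B_p^n)=P(B_q^n)=\frac{c_p^{\,n}}{\Gamma(1+\frac np)\Gamma(1+\frac nq)},
\qquad c_p:=4\,\Gamma(1+\tfrac1p)\,\Gamma(1+\tfrac1q).
$$

Let $\mathcal L_p^n$ be the class of bodies $K\subset\mathbb R^n$ whose norm embeds isometrically in $L_p$. Equivalently,
$$
\|x\|_K^p=\int_{S^{n-1}}|b\cdot x|^p\,d\mu(b) \tag{1}
$$
for a finite positive measure $\mu$ whose support spans $\mathbb R^n$. (For an embedding $x\mapsto x\cdot f$ into $L_p(m)$, take the image of $|f|^pm$ under $f/|f|$.) The class is invariant under $GL(n)$ and contains all $n$-dimensional central sections of all $B_p^N$.

### Previous results

Mahler conjectured that $P(K)\ge 4^n/n!$ for every $K$.

- Reisner [Re] proved this for zonoids, or equivalently for subspaces of $L_1$.
- Karasev [Ka] proved it for hyperplane sections and projections of $\ell_p$-balls and Hanner polytopes, using symplectic reduction.
- Iriyeh and Shibata [IS] proved it for $n=3$.
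- Preprints of OpenAI, released in October 2026, prove it for all $K$, with equality exactly for linear images of Hanner polytopes [O1]. They also show that $\operatorname{int}K\times\operatorname{int}K^\circ$ has Gromov width $4$ [O2].

Stability estimates for Mahler's inequality are known for zonoids [BH] and near Hanner polytopes [NPRZ, Ki].

These results determine the minimal volume product of subspaces of $L_p$ for $p=1$ and $p=\infty$. The case $p=2$ is trivial. To my knowledge the minimum was not known for other $p$, even for hyperplane sections of $B_p^{n+1}$. For isotropic $\mu$, the inequalities of Ball, Barthe and Lutwak–Yang–Zhang (see [LYZ]) give $|K|\le|B_p^n|$ and $|K^\circ|\ge|B_q^n|$. These point in opposite directions, so they do not compare the products.

### New results

**Theorem 1.** *Every $K\in\mathcal L_p^n$ satisfies*
$$
P(K)\ge P(B_p^n),
$$
*with equality if and only if $K$ is a linear image of $B_p^n$.*

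**Corollary 2.** *Let $1\le p\le\infty$ and $1\le n\le N$. Every $n$-dimensional central section and every $n$-dimensional linear image of $B_p^N$ has volume product at least $P(B_p^n)$. For $p\notin\{1,2,\infty\}$, the section by a subspace $E$ gives equality if and only if $E$ is spanned by vectors with disjoint supports.*

This improves Karasev's theorem for $\ell_p$-balls in both the codimension and the constant. The constant also improves on what [O1] gives for these bodies. Indeed, $P(B_p^n)>4^n/n!$ for $n\ge2$ and $1<p<\infty$, and Stirling's formula gives
$$
\lim_{n\to\infty}\Big(\frac{P(B_p^n)}{4^n/n!}\Big)^{1/n}=\frac{p^{1/p}q^{1/q}c_p}{4}>1 .
$$
The limit is the area of $\{t,s\ge0:\ t^p/p+s^q/q\le1\}$, which strictly contains the unit square. For $p=4$ it is about $1.46$.

Every symmetric polytope is a section of a cube. So the limiting case $p=\infty$ of Corollary 2 recovers the inequality of [O1], and with it the Hanner part of Karasev's theorem. No novelty is claimed for $p=1$ or $p=\infty$.

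Let $d$ denote the Banach–Mazur distance.

**Theorem 3.** *For $n\ge2$ and $p\ne2$ there is $\gamma=\gamma(n,p)>0$ such that every $K\in\mathcal L_p^n$ satisfies*
$$
P(K)\ge\Big(1+\gamma\,\big(d(K,B_p^n)-1\big)^{\max(1,2/p)}\Big)P(B_p^n).
$$
*For $p>2$ the exponent is optimal.*

Equip $\mathbb R^{2n}$ with $\omega_0=\sum dx_j\wedge dy_j$. Let $B^{2n}(c)$ be the open ball of radius $\sqrt{c/\pi}$; its volume is $c^n/n!$. The *Gromov width* of an open set is the supremum of those $c$ for which $B^{2n}(c)$ embeds in it symplectically. Put
$$
Q(x,y)=\|x\|_K^p+\|y\|_{K^\circ}^q,\qquad M_p(K)=\{Q<1\}\subset\mathbb R^{2n}.
$$

**Theorem 4.** *For every $K\in\mathcal L_p^n$, the Gromov width of $M_p(K)$ equals $c_p$.*

The domain $M_p(B_p^N\cap E)$ is a linear symplectic reduction of $M_p(B_p^N)$ in the sense of [Ka]. Thus these reductions preserve the Gromov width in every codimension.

### Method and credit

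The overall scheme comes from [O2]. One complexifies the forms $b\cdot x$, obtains a ball in a Kähler domain from a logarithmic pole, and maps that domain to phase space by a fibrewise monotone map. Lemma 6 below is a variant of [O2, §2], where the technique is traced to Demailly and Witt Nyström. Building a planar domain from a prescribed real part and its conjugate function is Gross's idea [Gs]. The role of the identity $1/p+1/q=1$ in planar areas appears in [Ka].

There are two new ingredients.

1. The lens of [O1, O2] is replaced by a nested family of domains built from the oscillator $|t|^p+|s|^q$ (Section 2).
2. The logarithmic pole is not obtained from powers of a holomorphic map. It is a maximum of sums of planar potentials, taken over all ways of dividing the capacity among the linear forms (Section 4).

No theorem of [Ka], [O1] or [O2] is used in the proofs.

## 2. A complex coordinate for the oscillator

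Write $r^{\langle\alpha\rangle}=|r|^\alpha\operatorname{sgn}r$, and write $w=t+iu$ for points of $\mathbb C$. "Homogeneous" always refers to positive scalars. Put $k=c_p/2\pi$.

**Lemma 5.** *There is a continuous odd function $s:\mathbb C\to\mathbb R$, homogeneous of degree $p-1$ and $C^1$ on $\mathbb C\setminus\{0\}$, with the following properties.*

*(a) The functions $\rho:=\partial s/\partial u$ and $h(w):=|t|^p+|s(w)|^q$ are positive on $\mathbb C\setminus\{0\}$.*

*(b) For $A>0$ let $D_A=\{h<A\}$ and*
$$
\psi_A(w)=\frac1{2\pi}\int_{D_A}\log|w-w'|\,\rho(w')\,d^2w' .
$$
*Then $\psi_A(w)\ge kA\log|w|$ for all $w$, with equality if $h(w)\ge A$.*

*(c) If $p\neq2$, the function $\sigma:=s^{\langle q-1\rangle}$ is not $\mathbb R$-linear.*

The functions $h$, $\sigma$, $\rho$ are homogeneous of degrees $p$, $1$, $p-2$ respectively. In particular, $D_A$ is bounded and $\rho$ is locally integrable.

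*Proof.* **Action–angle variables.** The vector field $(-q\,s^{\langle q-1\rangle},\,p\,t^{\langle p-1\rangle})$ is continuous, nonzero and tangent along the $C^1$ Jordan curve $|t|^p+|s|^q=1$. Hence this curve has a $C^1$ parametrization $(T,S)$ by $\theta\in\mathbb R/2\pi\mathbb Z$, starting at $(1,0)$, with
$$
T'=-k_0q\,S^{\langle q-1\rangle},\qquad S'=k_0p\,T^{\langle p-1\rangle} \tag{2}
$$
for some $k_0>0$. The map $(a,\theta)\mapsto(a^{1/p}T,a^{1/q}S)$ has Jacobian $TS'/p-ST'/q=k_0$. The curve encloses area $c_p$, so $k_0=k$.

The reflection symmetries of the curve and (2) show that:

- $T$ is an odd, strictly increasing function of $\cos\theta$;
- $S$ and $-T'$ are odd, strictly increasing functions of $\sin\theta$.

By (2), $T'$ is also Hölder continuous.

**The conjugate function.** The conjugate of a Hölder continuous periodic function $f$ is
$$
\tilde f(\theta)=\frac1{2\pi}\int_0^\pi\big(f(\theta-\tau)-f(\theta+\tau)\big)\cot\frac\tau2\,d\tau .
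$$
It is again Hölder continuous, by Privalov's theorem [Zy, Ch. III]. Put $U=\tilde T$. Comparing Fourier coefficients shows that $U$ is $C^1$ and that $U'$ is the conjugate of $T'$. Moreover,
$$
Z(\theta):=T(\theta)+iU(\theta)=F(e^{i\theta}),
$$
where $F$ is holomorphic in the unit disc and continuous on its closure. Since $T(\theta+\pi)=-T(\theta)$, we have $F(0)=0$ and $Z(\theta+\pi)=-Z(\theta)$.

Now use the identities
$$
\cos(\theta-\tau)-\cos(\theta+\tau)=2\sin\theta\sin\tau,\qquad
\sin(\theta+\tau)-\sin(\theta-\tau)=2\cos\theta\sin\tau .
$$
Together with the two monotonicity statements, they give the signs of the integrands defining $U$ and $U'$. We obtain
$$
\operatorname{sgn}U=\operatorname{sgn}(-T')=\operatorname{sgn}\sin\theta,\qquad
\operatorname{sgn}U'=\operatorname{sgn}T=\operatorname{sgn}\cos\theta .
$$
Consequently $W:=TU'-UT'>0$ and $\operatorname{Re}(e^{-i\theta}Z)>0$ for all $\theta$. Thus $\arg Z$ has positive derivative and $Z$ winds once around $0$. It follows that
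$$
(a,\theta)\mapsto w=a^{1/p}Z(\theta)
$$
is a $C^1$ diffeomorphism of $(0,\infty)\times\mathbb R/2\pi\mathbb Z$ onto $\mathbb C\setminus\{0\}$, with Jacobian $a^{2/p-1}W/p$. Define
$$
s\big(a^{1/p}Z(\theta)\big)=a^{1/q}S(\theta),\qquad s(0)=0 .
$$
This function is odd, homogeneous of degree $p/q=p-1$, and has the stated regularity.

**(a)** By construction $h(w)=a$. The function $\rho$ is the Jacobian of $(t,u)\mapsto(t,s)$. By the chain rule,
$$
\rho=\frac{kp\,a^{1-2/p}}{W(\theta)}>0,\qquad \rho\,dt\,du=k\,da\,d\theta .
$$

**(b)** The last formula gives
$$
\psi_A(w)=k\int_0^A\Big(\frac1{2\pi}\int_0^{2\pi}\log\big|w-a^{1/p}F(e^{i\theta})\big|\,d\theta\Big)da .
$$
The function $\log|w-a^{1/p}F|$ is subharmonic in the disc and $F(0)=0$. So the inner mean is at least $\log|w|$.

If $h(w)>a$, the outward ray from $w$ misses the curve $a^{1/p}Z$, so this curve has winding number zero about $w$. By the argument principle, $w-a^{1/p}F$ has no zero in the closed disc. The inner mean then equals $\log|w|$.

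**(c)** By (2), $\sigma(Z(\theta))=-T'(\theta)/(kq)$. Suppose that $\sigma$ is linear. It vanishes at $Z(0)=1$, so $T'=-\lambda U$ for a constant $\lambda$.

Write $T\sim\sum_{j\ge1}t_j\cos j\theta$, so that $U\sim\sum t_j\sin j\theta$. Then $(j-\lambda)t_j=0$ for all $j$. Since $T$ has the sign of $\cos\theta$, we have $t_1>0$. Therefore $\lambda=1$ and $T=\cos\theta$. Now (2) gives
$$
|\sin\theta|^p=(kq)^p\,(1-|\cos\theta|^p),
$$
and letting $\theta\to0$ forces $p=2$. ∎

## 3. A logarithmic pole gives a ball

Write $z=x+i\xi\in\mathbb C^n$ and $\omega_\Psi=2i\,\partial\bar\partial\Psi$. For $n=1$ this is $\Delta\Psi\,dx\wedge d\xi$. We abbreviate "plurisubharmonic" to "psh".

**Lemma 6.** *Let $\Omega\subset\mathbb C^n$ be a bounded open set containing $0$, and let $\Psi$ be smooth and strictly psh on $\Omega$. Let $V:\mathbb C^n\setminus\{0\}\to\mathbb R$ be continuous, and suppose that:*

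- *$V$ vanishes outside a compact subset of $\Omega$;*
- *$\Psi+V$ is psh on $\Omega\setminus\{0\}$;*
- *$V(z)\le\kappa\log|z|+C$ near $0$, where $\kappa>0$.*

*Then $B^{2n}(c)$ embeds symplectically in $(\Omega,\omega_\Psi)$ for every $0<c<2\pi\kappa$.*

*Proof.* Choose $\lambda\in(0,1)$ and $\kappa'$ with $c/2\pi<\kappa'<\lambda\kappa$. Choose $r_1>0$ with $\{|z|\le r_1\}\subset\Omega$. Put
$$
R_\eta(z)=\tfrac{\kappa'}2\log(|z|^2+\eta^2)-C_1,
$$
where $C_1$ is so large that $R_1<\Psi+\lambda V-2$ on $|z|=r_1$. Since $\kappa'<\lambda\kappa$, there is $r_0\in(0,r_1)$ with $R_0>\Psi+\lambda V+2$ on $|z|=r_0$. Fix $\eta\in(0,1)$ such that
$$
c':=\frac{2\pi\kappa' r_0^2}{r_0^2+\eta^2}>c .
$$
The function $R_\eta$ is smooth and strictly psh, and $R_0<R_\eta<R_1$.

Let $\chi_\delta$ be a standard mollifier, and put $G=\Psi+\lambda\,V*\chi_\delta$ on $\Omega'=\Omega\cap\{|z|>r_0/2\}$. Fix a compact neighbourhood $L\subset\Omega$ of the closure of $\{V\ne0\}$. For small $\delta$ we have $G=\Psi$ on $\Omega'\setminus L$. Near $L\cap\Omega'$ we have
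$$
G=\lambda\,(\Psi+V)*\chi_\delta+(\Psi-\lambda\,\Psi*\chi_\delta).
$$
The first term is psh, and the second tends to $(1-\lambda)\Psi$ in $C^2(L)$. So for small $\delta$ the function $G$ is smooth and strictly psh on $\Omega'$. For small $\delta$ we also have $R_\eta>G+1$ near $|z|=r_0$, and $G>R_\eta+1$ near $|z|=r_1$.

Choose a smooth convex function $m$ with $m(r)=|r|$ for $|r|\ge1$, and put $\operatorname{rmax}(a,b)=\frac12(a+b+m(a-b))$. This function is convex, and its partial derivatives are nonnegative with sum $1$. It therefore preserves strict plurisubharmonicity. Hence
$$
\Psi_1=\begin{cases}R_\eta,&|z|\le r_0,\\ \operatorname{rmax}(R_\eta,G),&r_0\le|z|\le r_1,\\ G,&|z|\ge r_1\end{cases}
$$
is smooth and strictly psh on $\Omega$, and $\Psi_1-\Psi$ has compact support.

All convex combinations of $\omega_\Psi$ and $\omega_{\Psi_1}$ are Kähler, and the difference of these forms has a compactly supported primitive. Moser's argument [Mo] gives a symplectomorphism $(\Omega,\omega_\Psi)\cong(\Omega,\omega_{\Psi_1})$.

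Finally, let $\vartheta=\frac12\sum(x_j\,d\xi_j-\xi_j\,dx_j)$ and $g(z)=2\kappa'/(|z|^2+\eta^2)$. Then $\omega_{R_\eta}=d(g\vartheta)$, and the map $z\mapsto\sqrt{g(z)}\,z$ pulls $\vartheta$ back to $g\vartheta$. This map is therefore a symplectomorphism of $(\{|z|<r_0\},\omega_{\Psi_1})$ onto $B^{2n}(c')$. ∎

## 4. The main construction

Let $K$ and $\mu$ be as in (1). For $z=x+i\xi\in\mathbb C^n$ write $b\cdot z=b\cdot x+i\,b\cdot\xi$, and define
$$
H(z)=\int h(b\cdot z)\,d\mu(b),\qquad y(z)=\int s(b\cdot z)\,b\,d\mu(b),\qquad \Phi(z)=(x,y(z)).
$$
The function $H$ is continuous, homogeneous of degree $p$, and positive off the origin. Thus
$$
\Lambda:=\Phi(\{H\le1\})
$$
is compact. Hölder's inequality gives
$$
y(z)\cdot v=\int s(b\cdot z)\,(b\cdot v)\,d\mu\le\Big(\int|s(b\cdot z)|^q\,d\mu\Big)^{1/q}\|v\|_K\qquad(v\in\mathbb R^n). \tag{3}
$$
Consequently
$$
Q(\Phi(z))\le H(z),\qquad \Lambda\subset\{Q\le1\}. \tag{4}
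$$

The map $\Phi$ is injective. Indeed, $s(t+iu)$ is strictly increasing in $u$. So for $z=x+i\xi$ and $z'=x+i\xi'$ with $\xi\ne\xi'$,
$$
(y(z)-y(z'))\cdot(\xi-\xi')=\int\big(s(b\cdot z)-s(b\cdot z')\big)(b\cdot\xi-b\cdot\xi')\,d\mu>0 . \tag{5}
$$

**Proposition 7.** *For every open set $O\supset\Lambda$ and every $0<c<c_p$, the ball $B^{2n}(c)$ embeds symplectically in $O$.*

*Proof.* **Step 1: reduction to finite sums.** Let $\mu_j\to\mu$ weakly, with each $\mu_j$ finitely supported. The corresponding $H_j$ and $\Phi_j$ converge to $H$ and $\Phi$ locally uniformly. Choose $a>1$ with $\Phi(\{H\le a\})\subset O$. By homogeneity, $H_j\ge H/a$ for large $j$. For large $j$, therefore, the support of $\mu_j$ spans $\mathbb R^n$ and $\Phi_j(\{H_j\le1\})\subset O$.

So we may assume that $\mu$ is finitely supported. By homogeneity, the weights can be absorbed into the vectors:
$$
H(z)=\sum_{l=1}^Nh(b_l\cdot z),\qquad y(z)=\sum_{l=1}^Ns(b_l\cdot z)\,b_l ,
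$$
where the nonzero vectors $b_l$ span $\mathbb R^n$. Put $\Omega=\{H<1\}$.

**Step 2: a Kähler form.** Fix an integer $m>3N$ with $c<c_p(1-3N/m)$. Let $\varepsilon>0$ be so small that
$$
D_{j/m}+\{|w|\le\varepsilon\}\subset D_{(j+1)/m}\qquad(1\le j\le m). \tag{6}
$$
A superscript $\varepsilon$ denotes convolution on $\mathbb C$ with a smooth radial probability density supported in $\{|w|\le\varepsilon\}$. Then
$$
\Delta\psi_A^\varepsilon=(\rho\mathbf 1_{D_A})^\varepsilon,\qquad \partial_us^\varepsilon=\rho^\varepsilon>0 .
$$
The second identity holds because $s$ is $C^1$ on almost every vertical line and $\rho$ is locally integrable.

Put $\Psi(z)=\sum_l\psi_2^\varepsilon(b_l\cdot z)$. If $z\in\Omega$, then each $b_l\cdot z$ lies in $D_1$, and on $D_1$ we have $\Delta\psi_2^\varepsilon=\rho^\varepsilon$ by (6). Hence on $\Omega$
$$
\omega_\Psi=\sum_l\rho^\varepsilon(b_l\cdot z)\;d(b_l\cdot x)\wedge d(b_l\cdot\xi). \tag{7}
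$$
Since the $b_l$ span, $\Psi$ is strictly psh on $\Omega$.

**Step 3: the pole.** Put $V_0=0$ and
$$
V_j(w)=\frac{kj}{m}\log|w|-\psi^\varepsilon_{j/m}(w)\qquad(1\le j\le m).
$$
These functions have three properties.

(i) *$V_j\le0$.* Subharmonicity gives $\psi_A^\varepsilon\ge\psi_A$, and Lemma 5(b) applies.

(ii) *$V_j(w)=0$ if $h(w)\ge(j+1)/m$.* By (6), the closed $\varepsilon$-disc about $w$ misses $D_{j/m}$. On that disc, $\psi_{j/m}$ equals the harmonic function $\frac{kj}m\log|\cdot|$. So convolution does not change its value at $w$.

(iii) *$\psi_2^\varepsilon+V_j$ is subharmonic on $\mathbb C$.* This holds because $D_{j/m}\subset D_2$, so that $\Delta(\psi_2^\varepsilon-\psi_{j/m}^\varepsilon)\ge0$.

Define
$$
V(z)=\max\Big\{\sum_{l=1}^NV_{j_l}(b_l\cdot z):\ j_l\in\mathbb Z_{\ge0},\ \ \sum_lj_l=m-3N\Big\}.
$$
This is a continuous function with values in $[-\infty,0]$. It is finite at each $z\ne0$, because we may put all the weight on one index $l$ with $b_l\cdot z\ne0$. By (iii), $\Psi+V$ is a maximum of finitely many psh functions, so it is psh. Each $\psi^\varepsilon_{j/m}$ is smooth, so near $0$
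$$
V(z)\le k(1-3N/m)\log|z|+C .
$$

It remains to control the support of $V$. Suppose that $H(z)\ge1-N/m$. The integers
$$
j_l'=\max\big(0,\ \lfloor m\,h(b_l\cdot z)\rfloor-1\big)
$$
satisfy $\sum j'_l\ge mH(z)-2N\ge m-3N$. Choose integers $0\le j_l\le j_l'$ with sum $m-3N$. For each $l$, either $j_l=0$ or $h(b_l\cdot z)\ge(j_l+1)/m$. By (i) and (ii), $V(z)=0$. Thus $V$ vanishes outside the compact set $\{H\le1-N/m\}\subset\Omega$.

Since $2\pi k=c_p$, Lemma 6 embeds $B^{2n}(c)$ in $(\Omega,\omega_\Psi)$. This holds for every sufficiently small $\varepsilon$.

**Step 4: passage to phase space.** Define
$$
\Phi_\varepsilon(z)=\Big(x,\ \sum_ls^\varepsilon(b_l\cdot z)\,b_l\Big).
$$
This map is smooth, and it is injective by the computation (5). By (7), on $\Omega$ we have
$$
\Phi_\varepsilon^*\omega_0=\sum_ld(b_l\cdot x)\wedge d\big(s^\varepsilon(b_l\cdot z)\big)=\omega_\Psi .
$$
So $\Phi_\varepsilon$ is a symplectic embedding of $(\Omega,\omega_\Psi)$. As $\varepsilon\to0$, it converges to $\Phi$ uniformly on $\{H\le1\}$. Hence $\Phi_\varepsilon(\Omega)\subset O$ for small $\varepsilon$. ∎

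## 5. Width, volume and equality

**Proof of Theorem 4.** Let $a>1$. By (4) and Proposition 7, the set $\{Q<a\}$ has width at least $c_p$. The map $(x,y)\mapsto(a^{-1/p}x,a^{-1/q}y)$ takes this set onto $M_p(K)$ and multiplies $\omega_0$ by $1/a$. So $M_p(K)$ has width at least $c_p/a$. Now let $a\to1$.

For the upper bound we use the supporting-cylinder argument of [AKO, Remark 4.2]. Choose $x_0\in\partial K$ and $y_0\in\partial K^\circ$ with $x_0\cdot y_0=1$. The functions $t=y_0\cdot x$ and $t'=x_0\cdot y$ form a conjugate pair in a linear symplectic coordinate system. On $M_p(K)$ they satisfy $|t|^p+|t'|^q<1$. This planar domain is symplectomorphic to a disc of area $c_p$. Gromov's nonsqueezing theorem [Gr] says that $B^{2n}(c)$ embeds symplectically in $B^2(c_p)\times\mathbb R^{2n-2}$ only if $c\le c_p$. ∎

**Proof of the inequality in Theorem 1.** A beta integral gives
$$
|\{Q\le1\}|=|K^\circ|\int_K(1-\|x\|_K^p)^{n/q}\,dx
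=P(K)\,\frac{\Gamma(1+\frac np)\Gamma(1+\frac nq)}{n!}.
$$
Symplectic embeddings preserve volume. Proposition 7 and outer regularity of Lebesgue measure therefore give $|\Lambda|\ge c_p^n/n!$. By (4),
$$
\frac{c_p^n}{n!}\le|\Lambda|\le|\{Q\le1\}|=\frac{P(K)}{P(B_p^n)}\cdot\frac{c_p^n}{n!}. \tag{8}
$$
This proves the inequality. ∎

Linear images of $B_p^n$ give equality, and for $p=2$ there are no other bodies in $\mathcal L_p^n$. The next proposition completes the proof of Theorem 1.

**Proposition 8.** *Let $p\ne2$ and $P(K)=P(B_p^n)$. Then every measure $\mu$ satisfying (1) is supported in $\{\pm b_1,\dots,\pm b_n\}$ for some basis $b_1,\dots,b_n$. In particular, $K$ is a linear image of $B_p^n$.*

*Proof.* By (8), the open set $M_p(K)\setminus\Lambda$ has measure zero, so it is empty.

We claim that $Q\circ\Phi=H$. Both sides are homogeneous of degree $p$. If they differed, then by (4) there would be a point $z$ with $Q(\Phi(z))<1<H(z)$. Then $\Phi(z)\in\Lambda=\Phi(\{H\le1\})$, which contradicts the injectivity of $\Phi$.

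So for each $z$, equality holds in (3) for some $v\in\partial K$. By the equality case of Hölder's inequality, there is $\lambda\ge0$ with $\sigma(b\cdot z)=\lambda\,b\cdot v$ for $\mu$-almost every $b$. By continuity this holds on all of $\operatorname{supp}\mu$. Thus, for every $z$, the function $b\mapsto\sigma(b\cdot z)$ agrees on $\operatorname{supp}\mu$ with a linear function.

Choose a basis $b_1,\dots,b_n$ in $\operatorname{supp}\mu$. Suppose that some $b=\sum\alpha_lb_l\in\operatorname{supp}\mu$ has two nonzero coefficients, say $\alpha_1$ and $\alpha_2$. Given $w_1,w_2\in\mathbb C$, choose $z$ with
$$
\alpha_1b_1\cdot z=w_1,\qquad \alpha_2b_2\cdot z=w_2,\qquad b_l\cdot z=0\quad(l>2).
$$
Since $\sigma$ is odd and homogeneous of degree one,
$$
\sigma(w_1+w_2)=\sigma(b\cdot z)=\sum_l\alpha_l\,\sigma(b_l\cdot z)=\sigma(w_1)+\sigma(w_2).
$$
So $\sigma$ is linear, contradicting Lemma 5(c). ∎

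**Proof of Corollary 2.** Let $1<p<\infty$. Theorem 1 applies directly to sections of $B_p^N$. The polar of a linear image of $B_p^N$ is linearly equivalent to a section of $B_q^N$, and $P(B_q^n)=P(B_p^n)$. The cases $p=1,\infty$ follow by continuity in $p$.

For $p\notin\{1,2,\infty\}$, Proposition 8 shows that a section by $E$ gives equality exactly when the coordinate functionals, restricted to $E$, lie on $n$ lines. Passing to the dual basis, this says that $E$ has a basis of disjointly supported vectors. ∎

## 6. Stability

We combine Proposition 8 with a first-variation estimate at $B_p^n$. In this section $p\ne2$ and $n\ge2$. The letters $i,l$ are indices, and subscripts on vectors denote coordinates.

Put $\varphi_0(x)=\sum|x_l|^p/p$. Its Legendre transform is $\varphi_0^*(y)=\sum|y_l|^q/q$. Let $X$ and $Y^*$ be independent random vectors with densities proportional to $e^{-\varphi_0}$ and $e^{-\varphi_0^*}$. Put $Y=\nabla\varphi_0^*(Y^*)$, so that $Y_l=(Y_l^*)^{\langle q-1\rangle}$.

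Let $\mathcal G\subset\mathbb R^n$ be the set of points with no zero coordinate. For $1\le i\le n$, $r\ge0$, $v\in S^{n-1}$ and $x\in\mathcal G$, define
$$
f_{i,r,v}(x)=(p-1)(v\cdot x)^2\int_0^1(1-\tau)\,|x_i+\tau r\,v\cdot x|^{p-2}\,d\tau\ \ge0 . \tag{9}
$$
Taylor's formula gives
$$
p\,r^2f_{i,r,v}(x)=|x_i+r\,v\cdot x|^p-|x_i|^p-p\,r\,x_i^{\langle p-1\rangle}\,v\cdot x . \tag{10}
$$
The function $f_{i,r,v}(x)$ is jointly continuous in $(r,v,x)$. This follows from (10) where $r>0$, and from (9) near $r=0$.

The next lemma uses an interlacing-densities argument of the kind found in [ENT].

**Lemma 9.** *If $v_i=0$, then $\mathbb Ef_{i,r,v}(X)<\mathbb Ef_{i,r,v}(Y)\le\infty$.*

*Proof.* The variables $A=|X_1|^p$ and $B=|Y_1|^p=|Y_1^*|^q$ have densities
$$
d_A(a)\propto a^{1/p-1}e^{-a/p},\qquad d_B(a)\propto a^{1/q-1}e^{-a/q}.
$$
Both have mean $1$. The ratio $d_B/d_A$ is a constant multiple of $(ae^{-a})^{1-2/p}$. Hence there are $0<a_1<a_2$ such that $(p-2)(d_B-d_A)$ is positive on $(a_1,a_2)$ and negative outside $[a_1,a_2]$.

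Call $g:(0,\infty)\to[0,\infty)$ *admissible* if $(p-2)g$ is strictly concave and $\mathbb Eg(A)<\infty$. Let $\ell$ be the affine function that agrees with such a $g$ at $a_1$ and $a_2$. Then $(g-\ell)(d_B-d_A)>0$ almost everywhere. Since $\mathbb E\ell(A)=\mathbb E\ell(B)$, we obtain
$$
\mathbb Eg(A)<\mathbb Eg(B). \tag{11}
$$

Suppose first that $r=0$. By independence and symmetry,
$$
\mathbb Ef_{i,0,v}(X)=\tfrac{p-1}2\;\mathbb EA^{1-2/p}\;\mathbb EA^{2/p},
$$
and the same formula holds for $Y$ with $B$ in place of $A$. Both $a^{1-2/p}$ and $a^{2/p}$ are admissible, so (11) gives the claim.

Now let $r>0$ and $b=e_i+rv$. By (10),
$$
p\,r^2\,\mathbb Ef_{i,r,v}(X)=\mathbb E|b\cdot X|^p-1,
$$
and likewise for $Y$. For $c\neq0$ put $g_c(a)=\frac12\big(|c+a^{1/p}|^p+|c-a^{1/p}|^p\big)$. Then
$$
g_c'(a)=\tfrac12\big((1+\tau)^{p-1}+(1-\tau)^{\langle p-1\rangle}\big),\qquad \tau=|c|\,a^{-1/p}.
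$$
For $\tau\ne1$, the $\tau$-derivative of the right side is $\frac{p-1}2\big((1+\tau)^{p-2}-|1-\tau|^{p-2}\big)$, which has the sign of $p-2$. Since $\tau$ decreases in $a$, the function $g_c$ is admissible.

Replace $X_l$ by $Y_l$ in $\mathbb E|b\cdot X|^p$, one coordinate at a time. The vector $b$ has at least two nonzero coordinates, so at each step the sum of the other terms is almost surely nonzero. Condition on that sum and apply (11) to $g_c$. Every step with $b_l\ne0$ strictly increases the expectation. ∎

**Proof of Theorem 3.** Put $\alpha=\max(1,2/p)$ and suppose that the inequality fails for every $\gamma>0$. Then there are $K_j\in\mathcal L_p^n$ with
$$
\delta_j:=d(K_j,B_p^n)-1>0,\qquad 0\le\varepsilon_j:=\log\frac{P(K_j)}{P(B_p^n)}=o(\delta_j^\alpha).
$$
John's theorem gives $\delta_j\le n$, so $\varepsilon_j\to0$. We pass to subsequences freely.

**Step 1: normalization.** We claim that, after linear changes of variables,
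$$
\|x\|_{K_j}^p=\sum_{i=1}^n\int|x_i+\beta\cdot x|^p\,d\nu_{ij}(\beta), \tag{12}
$$
where:

- the $\nu_{ij}$ are probability measures with mean zero, supported in a fixed ball $\{|\beta|\le R\}$;
- they converge weakly to the point mass at $0$ as $j\to\infty$;
- $|\beta_i|\le o(1)\,|\beta|$ uniformly on $\operatorname{supp}\nu_{ij}$.

To see this, put $K_j$ in John's position. The measures $\mu_j$ in (1) then have bounded mass, so we may assume that they converge weakly. The limit represents a body with volume product $P(B_p^n)$. By Proposition 8, after one fixed linear change the limit measure is supported in $\{\pm e_1,\dots,\pm e_n\}$ and gives mass $1$ to each pair.

Partition the sphere into $n$ Borel sets such that $|b_i|=\max_l|b_l|$ on the $i$-th set. Push the restriction of $|b_i|^p\mu_j$ to that set forward under $b\mapsto b/b_i$. The resulting measure lives on the face $\{b_i=1\}$ of the cube and tends weakly to the point mass at $e_i$. In particular, its mass $m_{ij}$ tends to $1$.

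Divide this measure by $m_{ij}$ and dilate it by $m_{ij}^{1/p}$. None of these operations changes the integral of $|b\cdot x|^p$. We now have probability measures on hyperplanes parallel to $e_i^\perp$, and their barycentres tend to $e_i$.

Let $L_j\to\mathrm{Id}$ be the linear map that sends these barycentres to $e_1,\dots,e_n$. Let $\nu_{ij}$ be the law of $\beta=L_jb-e_i$. It is supported in $L_j(e_i^\perp)$, and the claim follows.

**Step 2: the size of the perturbation.** Put
$$
\lambda_j=\sum_i\int|\beta|^2\,d\nu_{ij},\qquad \varphi_j=\frac1p\|\cdot\|_{K_j}^p .
$$
Then $\lambda_j\to0$, and $\lambda_j>0$ because $\delta_j>0$. The $\nu_{ij}$ have mean zero, so (10) and (12) give, on $\mathcal G$,
$$
\varphi_j=\varphi_0+\lambda_jf_j,\qquad f_j=\int f_{i,r,v}\,d\pi_j(i,r,v).
$$
Here $\pi_j$ is the probability measure on the compact set $\{1,\dots,n\}\times[0,R]\times S^{n-1}$ obtained from the measures $|\beta|^2\nu_{ij}/\lambda_j$ by writing $\beta=rv$.

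We may assume that $\pi_j\to\pi$ weakly. By Step 1, $\pi$ is supported in $\{v_i=0\}$. By joint continuity, $f_j\to f:=\int f_{i,r,v}\,d\pi$ locally uniformly on $\mathcal G$.

The derivative of $|t|^p$ is locally Hölder with exponent $\min(p-1,1)$. So (10) is at most $Cr^{\min(p,2)}$ for $|x|\le1$ and $r\le R$. By Jensen's inequality, $0\le\varphi_j-\varphi_0\le C\lambda_j^{1/\alpha}$ on the unit sphere. Hence $\delta_j^\alpha\le C\lambda_j$, and therefore
$$
\varepsilon_j=o(\lambda_j). \tag{13}
$$

**Step 3: the first variation.** We have $\varphi_j^*=\frac1q\|\cdot\|_{K_j^\circ}^q$. The integrals of $e^{-\varphi_j}$ and $e^{-\varphi_j^*}$ are fixed multiples of $|K_j|$ and $|K_j^\circ|$. By Jensen's inequality,
$$
\begin{aligned}
\varepsilon_j&=\log\mathbb Ee^{(\varphi_0-\varphi_j)(X)}+\log\mathbb Ee^{(\varphi_0^*-\varphi_j^*)(Y^*)}\\
&\ge-\lambda_j\,\mathbb Ef_j(X)+\mathbb E(\varphi_0^*-\varphi_j^*)(Y^*).
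\end{aligned} \tag{14}
$$

Consider the first term. Let $j$ be large, $(i,r,v)\in\operatorname{supp}\pi_j$ and $\tau\in[0,1]$. The vectors $b=e_i+\tau rv$ are bounded and satisfy $b_i\ge1/2$. So the density and each moment of $b\cdot X$ are uniformly bounded.

Fix $\kappa>1$ with $\kappa^2(2-p)<1$. Then $\mathbb E|b\cdot X|^{\kappa^2(p-2)}$ is uniformly bounded. By (9) and the inequalities of Hölder and Jensen, $\mathbb Ef_j(X)^\kappa$ is bounded for large $j$. Uniform integrability now gives
$$
\mathbb Ef_j(X)\to\mathbb Ef(X)<\infty .
$$

For the second term, fix $y\in\mathcal G$ and let $x^{(j)}$ maximize $x\cdot y-\varphi_j(x)$. Then
$$
(\varphi_0^*-\varphi_j^*)(y)\ge(\varphi_j-\varphi_0)(x^{(j)})\ge0 .
$$
The points $x^{(j)}$ are bounded, because $\varphi_0(x^{(j)})\le\varphi_j(x^{(j)})\le x^{(j)}\cdot y$. Each limit point maximizes $x\cdot y-\varphi_0(x)$. So $x^{(j)}\to\nabla\varphi_0^*(y)\in\mathcal G$, and hence $f_j(x^{(j)})\to f(\nabla\varphi_0^*(y))$. Fatou's lemma gives
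$$
\liminf_j\lambda_j^{-1}\,\mathbb E(\varphi_0^*-\varphi_j^*)(Y^*)\ge\mathbb Ef(Y).
$$

Combining these two limits with (14) and Lemma 9, we get
$$
\liminf_j\frac{\varepsilon_j}{\lambda_j}\ge\int\big(\mathbb Ef_{i,r,v}(Y)-\mathbb Ef_{i,r,v}(X)\big)\,d\pi>0 .
$$
This contradicts (13) and proves the inequality.

**Optimality for $p>2$.** Every body satisfies $P(K)\le d(K,B_p^n)^n\,P(B_p^n)$. For $t>0$, the body defined by $\|x\|^p=\sum|x_l|^p+t|x_1+x_2|^p$ is not a linear image of $B_p^n$, by Proposition 8. These bodies tend to $B_p^n$ as $t\to0$. So no exponent smaller than $1$ is possible. ∎
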